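\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Arbitrary Spectral Edge of Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

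\begin{document}
\maketitle

\begin{abstract}
We prove that for each $n\ge 4$ and $k\ge 1$, every vector in
\[
\{(\mu_1,\dots,\mu_k): 0\le \mu_1\le\dots\le\mu_k\le n-2\}
\]
is a limit of the first $k$ positive Laplace eigenvalues of closed arithmetic hyperbolic $n$-manifolds. For the finite covers of a suitable fixed manifold, these are exactly the limit points. This is a counterpart of a theorem of Dong and McKenzie on regular graphs. Our manifolds are random covers, glued along crossing totally geodesic hypersurfaces, whose sheets are indexed by a polynomial code. To exclude unwanted eigenvalues, we show that the low spectral projection is stable under resampling the gluing, and deduce that it depends on the gluing locally.
\end{abstract}

\section{Introduction}

For a closed connected Riemannian manifold $X$, let $0=\lambda_0(X)<\lambda_1(X)\le\lambda_2(X)\le\cdots$ be the eigenvalues of the Laplacian. If the metric may be chosen freely, then in dimension at least three any finite part of this sequence can be prescribed \cite{CdV}. Requiring curvature $-1$ changes the problem completely, since Mostow rigidity leaves no parameter to adjust. There is also a restriction of Alon--Boppana type: by Cheng's theorem \cite{Cheng}, hyperbolic $n$-manifolds of growing volume satisfy $\limsup\lambda_k\le (n-1)^2/4$ for each fixed $k$. This leads to the following question, which belongs to Sarnak's program on the spectra of locally uniform geometries \cite{Sarnak}.

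\begin{question}\label{q:main}
For which $0\le\mu_1\le\dots\le\mu_k\le (n-1)^2/4$ is there a sequence of closed hyperbolic $n$-manifolds $X_m$ with $\lambda_i(X_m)\to\mu_i$ for all $1\le i\le k$?
\end{question}

For regular graphs the corresponding question is settled. Alon and Wei \cite{AW} treated one nontrivial eigenvalue, and Dong and McKenzie \cite{DM} showed that every vector allowed by the Alon--Boppana bound occurs. The latter authors asked whether the same is true of hyperbolic surfaces. For arithmetic surfaces and $k=1$, the answer is yes, by work of Magee \cite{Magee} and of Hide and Petri \cite{HP}. We consider dimensions $n\ge4$, where the fundamental group is far from free and the usual models of random covers are unavailable. Congruence manifolds are defined in Section~\ref{sec:cong}; every closed arithmetic hyperbolic manifold of simplest type is commensurable to one.

\begin{thm}\label{thm:main}
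Fix $n\ge4$, $k\ge1$ and a congruence hyperbolic $n$-manifold $M_0$. For all $0\le\mu_1\le\dots\le\mu_k\le n-2$, there are connected finite covers $X_1,X_2,\dots$ of $M_0$, with injectivity radius tending to infinity, such that
\[
\lim_{m\to\infty}\lambda_i(X_m)=\mu_i\quad(1\le i\le k),\qquad \liminf_{m\to\infty}\lambda_{k+1}(X_m)\ge n-2 .
\]
\end{thm}

\begin{cor}\label{cor:exact}
For every $n\ge4$ and $k\ge1$ there is a closed hyperbolic $n$-manifold such that the set of limit points of $(\lambda_1,\dots,\lambda_k)$ along sequences of its connected finite covers is exactly
\[
\{(\mu_1,\dots,\mu_k): 0\le \mu_1\le\dots\le\mu_k\le n-2\}.
\]
\end{cor}

The number $n-2$ is smaller than Cheng's bound, but no other family of manifolds allows a larger one in Theorem~\ref{thm:main}. Indeed, a Bochner argument in the style of Li and Wang \cite{LW} shows that $\mu_1=0$ forces $\mu_2\le n-2$. We include this argument in Appendix~\ref{app} for completeness. We do not determine which individual vectors with $\mu_k>n-2$ occur, and we do not treat $n=2,3$.

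To describe the construction, write $\mu_i=s_i(n-1-s_i)$ with $0<s_i<1$. We do the following.
\begin{enumerate}
\item Take a deep congruence cover $M$ of $M_0$, and two families of totally geodesic hypersurfaces in it, the \emph{mixing walls} and the much denser \emph{exit walls}.
\item Take many copies of $M$, called sheets, and mark $k$ of them. Along each mixing wall, reglue the sheets at random, leaving the marked ones alone.
\item For each $i$, choose a sparse random set of exit walls, which a geodesic crosses at rate $s_i$. Along these, glue the $i$th marked sheet to an unmarked one.
\end{enumerate}
A geodesic of length $R$ then stays in the $i$th marked sheet with probability about $e^{-s_iR}$, and this produces an eigenvalue near $\mu_i$. Most of the work is to show that nothing else appears below $n-2$.

\subsection{Proof techniques}

In \cite{AW,DM}, each eigenvalue comes from a gadget, and the gadgets are attached to a large expander at well separated vertices. A hyperbolic manifold admits no such local surgery. We can only reglue along whole hypersurfaces, and where two of them cross, the two permutations of the sheets must commute. The obvious way to arrange this is a fiber product of one cover for each $\mu_i$. But then one expects products of eigenfunctions to contribute unwanted eigenvalues, with parameters $s_i+s_{i'}$.

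We instead index the sheets by polynomials of bounded degree on a quadric over a finite field. Each wall is a point of this quadric. It reads the value of the polynomial at that point and, depending on the value, adds a polynomial which vanishes at all the walls that it crosses. This makes the permutations commute. The marked sheets are the constants $1,\dots,k$. Any other polynomial takes these values rarely, so that it is moved by almost every mixing wall.

To bound the number of small eigenvalues, we use neither high moments nor a local law. Let $P$ be a smoothed projection onto the new eigenvalues below $n-2-\epsilon$. First, we show that the total influence of the gluing data on $P$ is only polylogarithmic, relative to its Hilbert--Schmidt norm. Second, we use $\lambda_1(M)\ge n-2$ to show that the effect of resampling a wall decays exponentially away from that wall. By the Efron--Stein inequality, the kernel of $P$ at a point is therefore nearly independent of all walls at intermediate distance. Third, for a kernel with this property we compute the spectral measure below $n-2$. It consists of $k$ atoms, each of mass at most about one. All errors in this argument are relative to the size of $P$, so we never need precise knowledge of the planted eigenvalues or eigenfunctions.

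\subsection{Related work}

The marked sheets play the role of the percolated graph in \cite{DM}, and our test eigenfunction \eqref{eq:psi} is modeled on the Kesten--Stigum vector used there. Covers built from geodesic hypersurfaces go back to Millson \cite{Millson}. The aim of extending one sheet to a finite cover is familiar from the canonical completion of Haglund and Wise \cite{HW}. Our permutations resemble the rounds of a Feistel network, acting on a code of Reed--Muller type.

In dimension at least three, Mukherjee \cite{Muk} approximates any prescribed ratios of the first $k$ eigenvalues, using covers that factor through a free group. At curvature $-1$ those eigenvalues tend to zero. Hide and Magee \cite{HM} constructed surfaces with nearly optimal spectral gap, and Magee and Thomas \cite{MT} constructed flat unitary bundles with nearly optimal gap in higher dimension; these bundles do not come from covers. Bonifacio \cite{Bon} obtained bounds on $\lambda_2$ in terms of $\lambda_1$ by bootstrap methods. The special role of $n-2$ for congruence manifolds was found by Burger, Li and Sarnak \cite{BLS}. The matching lower bound, which we use, was deduced by Bergeron and Clozel \cite{BC} from the work of Arthur.

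\section{Preliminaries}

\noindent\textbf{Notation.} We fix $n\ge4$ and write $G=\SO_0(n,1)$ and $[k]=\{1,\dots,k\}$. The Laplacian $\Delta$ is nonnegative. The measures on a closed manifold $M$, on its unit tangent bundle $SM$, and on spheres have total mass one, and $|O|$ is the measure of $O\subseteq M$. For $(x,\xi)\in SM$ and $R>0$ we write $\iota_R(x,\xi)=(y,\eta)$, where $y=\exp_x(R\xi)$ and $\eta$ points back along the segment. The map $\iota_R$ is a measure preserving involution.

\subsection{Spherical means}

Let $S_R$ be the operator that averages over spheres of radius $R$. On any hyperbolic manifold, $S_R=\varphi_R(\Delta)$, where $\varphi_R$ is the spherical function. For $0\le s\le (n-1)/2$,
\[
\varphi_R\big(s(n-1-s)\big)=e^{-sR}\int_{S^{n-1}}\Big(\sin^2\frac\alpha2+e^{-2R}\cos^2\frac\alpha2\Big)^{-s}d\xi ,
\]
where $\alpha$ is the angle between $\xi$ and a fixed direction. The function $\varphi_R$ is positive and strictly decreasing on $[0,n-2]$. On $[n-2,\infty)$ it satisfies $|\varphi_R|\le\varphi_R(n-2)$, and it vanishes at infinity. Splitting the integral at $\alpha=e^{-R}$ gives, uniformly for $0\le s\le 1$,
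\begin{equation}\label{eq:sph}
\varphi_R\big(s(n-1-s)\big)=\bc(s)e^{-sR}+O(e^{-R}),\qquad \bc(s):=\int_{S^{n-1}}\Big(\sin\frac\alpha2\Big)^{-2s}d\xi .
\end{equation}

\begin{lemma}\label{lem:atoms}
Let $0<s_1<\dots<s_k<1$ and $\mu_i=s_i(n-1-s_i)$. Suppose that a finite positive measure $\mathfrak m$ on $[0,\infty)$ satisfies
\[
\int\varphi_R\,d\mathfrak m=\sum_{i=1}^k m_i\,\bc(s_i)e^{-s_iR}+O(e^{-R})\qquad(R=1,2,\dots).
\]
Then the restriction of $\mathfrak m$ to $[0,n-2)$ is $\sum_i m_i\delta_{\mu_i}$.
\end{lemma}

\begin{proof}
By \eqref{eq:sph}, the left side is $\int_{s<1}\bc(s)e^{-sR}\,d\mathfrak m+O(e^{-R})$. Multiply by $e^{s_1R}$ and let $R\to\infty$. This shows that there is no mass below $\mu_1$ and that the mass at $\mu_1$ is $m_1$. Remove this atom and repeat. After $k$ steps the remaining integral is $O(e^{-R})$, so no mass is left in $\{s<1\}$.
\end{proof}

\subsection{Congruence manifolds}\label{sec:cong}

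Let $\KK\ne\mathbb Q$ be a totally real number field with ring of integers $\mathcal O$. Let $q$ be a quadratic form on $\KK^{n+1}$ of signature $(n,1)$ at one real place and positive definite at the others. A \emph{congruence manifold} is a quotient $\Gamma\backslash\HH^n$, where $\Gamma\subset G$ is a torsion-free congruence subgroup of $\SO(q,\mathcal O)$. It is closed.

\begin{thm}[Bergeron--Clozel \cite{BC}]\label{thm:BC}
Each eigenvalue of a congruence manifold either equals $l(n-1-l)$ for an integer $0\le l<\frac{n-1}2$, or is at least $(\frac{n-1}{2})^2-(\frac12-\frac1{(n+1)^2+1})^2$.
\end{thm}

Since $n\ge4$, this gives $\lambda_1\ge n-2$. It also gives an interval around $n-2$, depending only on $n$, that contains no other eigenvalue. We need the following consequence for the geodesic flow.

\begin{lemma}\label{lem:mixing}
Let $M$ be a congruence manifold. Let $K$ be a positive rotation invariant operator of trace one on $L^2(S^{n-1})$, acting fiberwise on $L^2(SM)$. If $u$ is a square integrable function on $SM$ with values in a Hilbert space and $U=K^{1/2}u$, then for $R\ge1$,
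\[
\Big|\int\langle U,U\circ\iota_R\rangle-\Big\|\int U\Big\|^2\Big|\le C_nRe^{-R}\|u\|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is scalar and has mean zero. Write $M=\Gamma\backslash\HH^n$. Every nontrivial irreducible constituent of $L^2(\Gamma\backslash G)$ has a nonzero diagonal matrix coefficient that lies in $L^{n-1+\delta}(G)$ for all $\delta>0$. For spherical constituents this follows from $\lambda_1\ge n-2$ and \eqref{eq:sph}. For nonspherical ones it follows from the classification of the unitary dual of $G$ \cite{Hirai}. By \cite[Theorem 2.1]{Shalom}, if $u_1,u_2\in L^2(\Gamma\backslash G)$ have mean zero, their $\SO(n)$-spans have dimensions $d_1,d_2$, and $g\in G$ moves the origin a distance $R$, then
\[
|\langle gu_1,u_2\rangle|\le C_nRe^{-R}\sqrt{d_1d_2}\,\|u_1\|\|u_2\| .
\]
Now decompose $u=\sum_lu_l$ into spherical harmonics on the fibers. The $\SO(n)$-span of $u_l$ has dimension at most $d_l$, the dimension of the harmonics of degree $l$. The operator $K$ acts on $u_l$ by a scalar $\gamma_l\ge0$, and $\sum_l d_l\gamma_l=1$. Our bound is therefore $C_nRe^{-R}(\sum_l\sqrt{d_l\gamma_l}\,\|u_l\|)^2\le C_nRe^{-R}\|u\|^2$.
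\end{proof}

\subsection{Hyperplanes}

Let $\nu$ be the invariant measure on hyperplanes of $\HH^n$, normalized so that those crossing a segment of length $R$ have measure $R$.

\begin{lemma}\label{lem:both}
If a hyperplane is within distance $r$ of $x$, then the directions $\xi$ for which it is also within distance $r$ of $\exp_x(R\xi)$ have measure $O_r(e^{-R})$. The hyperplanes within distance $r$ of both ends of a segment of length $R$ have $\nu$-measure $O_r(e^{-R})$.
\end{lemma}

\begin{proof}
Suppose that the hyperplane is at distance $r_0\le r$ from $x$, in direction $\xi_0$. The condition on $\xi$ is $|\cosh r_0\sinh R\,\langle\xi,\xi_0\rangle-\sinh r_0\cosh R|\le\sinh r$. It confines $\langle\xi,\xi_0\rangle$ to an interval of length $O_r(e^{-R})$. The second claim follows by Fubini's theorem and rotation invariance.
\end{proof}

From now on $M_0=\Gamma\backslash\HH^n$. Passing to a congruence cover and rescaling $q$, we assume that no element of $\Gamma$ has eigenvalue $-1$ and that $q$ represents $1$. Write $v\cdot w$ for the bilinear form and $V$ for the affine quadric $v\cdot v=1$. We identify $v\in V(\KK)$ with the cooriented hyperplane $v^\perp$. Distinct vectors in one $\Gamma$-orbit give distinct hyperplanes. We say that $v$ and $w$ \emph{meet} if their closures in $\HH^n\cup\partial\HH^n$ intersect, that is, if $|v\cdot w|\le1$. In particular $v$ meets itself.

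Each $\Gamma$-orbit in $V(\KK)$ projects to a closed immersed totally geodesic hypersurface, and there are infinitely many of these. Distinct such hypersurfaces equidistribute, by the theorem of Mozes and Shah \cite{MS}, since $\SO_0(n-1,1)$ is a maximal connected subgroup of $G$. We use this in the following form.

\begin{lemma}\label{lem:equi}
There are $\Gamma$-orbits $\cE_1,\cE_2,\dots\subset V(\KK)$, no two sharing a hyperplane, and numbers $t_j\to0$, such that $t_j\sum_{v\in\cE_j}\delta_v\to\nu$ vaguely.
\end{lemma}

We apply the lemma only to bounded sets of hyperplanes defined by their distance to given points, and by whether and at what angle they cross given segments or rays. These sets have $\nu$-null boundary. They form compact families modulo $\Gamma$, so the convergence is uniform in the points and rays.

\subsection{Influences}

Let $Y$ be a function, with values in a Hilbert space, of finitely many independent variables indexed by $v$. Write $Y^v$ for its value after the variable $v$ is resampled, and $\E_A$ for the expectation over the variables in $A$. The Hoeffding decomposition $Y=\sum_SY_S$ is orthogonal and satisfies
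\begin{equation}\label{eq:hoeff}
\E_AY=\sum_{S\cap A=\emptyset}Y_S,\qquad \E\|Y-Y^v\|^2=2\sum_{S\ni v}\E\|Y_S\|^2 .
\end{equation}
This gives the Efron--Stein inequality
\begin{equation}\label{eq:ES}
\E\|Y-\E_AY\|^2\le\sum_{v\in A}\E\|Y-Y^v\|^2 .
\end{equation}
We also use McDiarmid's inequality: if $Y$ is real and $|Y-Y^v|\le c_v$, then $\PP(Y\ge\E Y+1)\le\exp(-2/\sum_vc_v^2)$. See \cite{BLM}.

\section{Proof of Theorem \ref{thm:main}}

Fix $0<s_1<\dots<s_k<1$ and put $\mu_i=s_i(n-1-s_i)$. By Lemma~\ref{lem:equi}, we can fix one of its orbits, $\cA$, such that every segment of length one is crossed by a member of $\cA$ at an angle of at least $\pi/3$. Its members are the \emph{mixing walls}. For large $j$, put $\cE=\cE_j$ and $t=t_j$. The members of $\cE$ are the \emph{exit walls}.

For walls $v,w$, the numbers $v\cdot w$ have bounded denominators, and they lie in $[-1,1]$ at the definite places. So only finitely many of them lie in any bounded interval. Let $B$ be the set of those in $[-1,1]$, and put
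\[
\beta_v(z)=\prod_{b\in B}(v\cdot z-b).
\]
Thus $\beta_v(w)=0$ exactly when the walls $v$ and $w$ meet.

The quadric $V$ is geometrically irreducible and lies in no affine hyperplane, and $\cA$ is Zariski dense in it by Borel's density theorem. Hence the polynomials $\beta_v$, $v\in\cA$, have no common zero in $V(\overline\KK)$. The Nullstellensatz gives an identity $1=\sum_{v\in\cA}h_v\beta_v$ on $V$, with finitely many nonzero polynomials $h_v$ over $\KK$. Put $d=|B|+\max_v\deg h_v$.

Let $\fp$ be a prime of $\mathcal O$ with residue field $\Fp$, where $p$ is large enough that all these data reduce modulo $\fp$. Let $\Gamma_\fp\subset\Gamma$ be the kernel of reduction, and put $M=\Gamma_\fp\backslash\HH^n$. A \emph{wall of $M$} is a $\Gamma_\fp$-orbit of walls. It has a well defined reduction in $V(\Fp)$. We define the following spaces of functions $V(\Fp)\to\Fp$:
\[
W_v=\{h\beta_v:\deg h\le d\}\quad(v\in\cA),\qquad W_v=\Fp\,\beta_v\quad(v\in\cE),\qquad \Omega=\sum_{v\in\cA}W_v .
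\]
By the choice of $d$, the space $\Omega$ contains all polynomial functions of degree at most $|B|$. So it contains every $W_v$, and also the constant functions $1,\dots,k$, which we identify with $[k]$.

\begin{dfn}\label{def:cover}
Independently for each wall $v$ of $M$, choose a \emph{label} $(I_v,g_v)$ as follows. For a mixing wall, $I_v=\Fp\setminus[k]$. For an exit wall, $I_v=\{i\}$ with probability $ts_i$ for each $i\in[k]$, and $I_v=\emptyset$ otherwise. The wall is \emph{live} if $I_v\neq\emptyset$. Take $g_v$ uniformly in $W_v$ if $v$ is live, and $g_v=0$ if not. For $\omega\in\Omega$, put
\[
\sigma_v(\omega)=\begin{cases}\omega+g_v&\text{if }\omega(v)\in I_v,\\ \omega&\text{otherwise.}\end{cases}
\]
Let $X$ be obtained from $M\times\Omega$ by cutting along each wall $v$ and regluing by $\sigma_v$.
\end{dfn}

If $v$ and $w$ meet, then $\sigma_v$ does not change $\omega(w)$. It follows that $\sigma_v$ is a permutation and that it commutes with $\sigma_w$. For $x,y\in\HH^n$ off the walls, put $\rho(x,y)=\sigma_{v_1}^{\pm1}\cdots\sigma_{v_m}^{\pm1}$. Here $v_1,\dots,v_m$ are the walls crossed in order by a generic path from $x$ to $y$, and the signs record the direction of crossing. A small loop around an intersection of walls crosses each of them once in each direction. By commutativity, $\rho(x,y)$ does not depend on the path. The same holds for any subfamily of the walls.

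Thus $X$ is a finite, possibly disconnected, cover of $M$. We have $L^2(X)=L^2(M;\ell^2(\Omega))$, and
\[
S_Rf(x)=\int\rho(x,y)f(y)\,d\xi,\qquad y=\exp_x(R\xi).
\]
Let $\ell^2_0(\Omega)$ be the space of vectors with sum zero. The spectrum of $X$ consists of that of $M$ together with the \emph{new eigenvalues}, those of $\Delta$ on $\cH=L^2(M;\ell^2_0(\Omega))$.

\medskip\noindent\textbf{Order of limits.} The parameters $r,\kappa,R$ below are positive integers. We let $j\to\infty$ and take $p=p_j$ to grow sufficiently fast. In this way, each of the countably many conditions of the form ``$p$ is large in terms of $j,r,\kappa,R$'' holds for all large $j$. The symbol $o(1)$ refers to this limit, with $r,\kappa,R$ fixed. Constants never depend on $p$. They depend on $j$ or $R$ only when a subscript says so.

\begin{lemma}\label{lem:arith}
For $p$ large, the following hold.
\begin{enumerate}
\item[(a)] Fix $r$. The injectivity radius of $M$ exceeds $r$. Distinct walls $v,w$ that intersect a common ball of radius $r$ have distinct reductions, and $\beta_v(w)=0$ in $\Fp$ only if they meet.
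\item[(b)] For all $z\in V(\Fp)$ and all $r>0$, the points of $M$ within distance $r$ of a wall with reduction $z$ have measure at most $C_je^{(n-1)r}p^{-n}$.
\item[(c)] If $\omega\in\Omega\setminus[k]$, then $\omega(z)\in[k]$ for at most $C_jp^{n-1}$ points $z\in V(\Fp)$. If $\chi$ is a nontrivial character of $\Omega$, then the mixing walls $v$ with $\chi|_{W_v}=1$ have at most $C_jp^{n-1}$ distinct reductions.
\item[(d)] Both $|\Omega|$ and $[\Gamma:\Gamma_\fp]$ are at most $p^{C_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Only finitely many conjugacy classes of $\Gamma$ have translation length at most $2r$, and the nontrivial ones survive modulo $\fp$. The relevant products $v\cdot w$ take finitely many values, which stay distinct modulo $\fp$. This proves the last claim. If $v\equiv w$, it also gives $v\cdot w=1$. Then $q(v-w)=0$, so $v=w$.

(b) By strong approximation, $\Gamma/\Gamma_\fp$ is transitive on $V(\Fp)$, which has $(1+o(1))p^n$ points. So the measure does not depend on $z$. Each point is within distance $r$ of at most $C_je^{(n-1)r}$ walls. Now sum over $z$.

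(c) The quadric is geometrically irreducible modulo $\fp$. So a polynomial of bounded degree that is not identically zero on $V(\Fp)$ has $O_j(p^{n-1})$ zeros there. Apply this to each $\omega-i$. For the second claim, write $\chi$ as an additive character of $\Fp$ composed with a linear functional $\zeta$, and extend $\zeta$ to all functions on $V(\Fp)$. By the definition of $\Omega$, there is $h$ of degree at most $d$ such that $v\mapsto\zeta(h\beta_v)$ is not identically zero. This is a polynomial in $v$ of degree at most $|B|$.

(d) The dimension of $\Omega$ is bounded in terms of $j$, and $[\Gamma:\Gamma_\fp]\le p^{(n+1)^2}$.
\end{proof}

Fix $\epsilon>0$ so small that the intervals $(\mu_i-\epsilon,\mu_i+\epsilon)$ are disjoint and contained in $(0,n-2-\epsilon)$. The first of the next two propositions is proved in Section~\ref{sec:planted}, and the second in Sections~\ref{sec:local} and~\ref{sec:count}.

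\begin{prop}\label{prop:planted}
With probability $1-o(1)$, each interval $(\mu_i-\epsilon,\mu_i+\epsilon)$ contains a new eigenvalue of $X$.
\end{prop}

\begin{prop}\label{prop:count}
The expected number of new eigenvalues of $X$ in $[0,n-2-\epsilon]$, counted with multiplicity, is at most $k+o(1)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Markov's inequality, with probability at least $1/(k+1)-o(1)$ there are at most $k$ new eigenvalues in $[0,n-2-\epsilon]$. So for large $j$ there is a labeling with exactly $k$ of them, one in each interval $(\mu_i-\epsilon,\mu_i+\epsilon)$. None of them is zero, so $X$ is connected. Since $\lambda_1(M)\ge n-2$, we get $|\lambda_i(X)-\mu_i|<\epsilon$ for $i\in[k]$, and $\lambda_{k+1}(X)>n-2-\epsilon$. The injectivity radius of $X$ is at least that of $M$. Vectors with $0<\mu_1<\dots<\mu_k<n-2$ are dense among those in the theorem, and a diagonal argument finishes the proof.
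\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exact}]
Passing to a cover cannot increase $\lambda_k$. By Theorem~\ref{thm:main} applied to $M$, it therefore suffices to show that $\lambda_k(M)=n-2$ for large $p$.

In the normal coordinate $u$ of a hypersurface, the volume density is $\cosh^{n-1}u$, and $\cosh^{2-n}u$ is a square integrable eigenfunction with eigenvalue $n-2$. Cut it off smoothly at a large fixed distance $r$. For large $p$, the $r$-neighborhood of each mixing wall $v$ of $M$ is embedded. We obtain a unit vector $f_v$ supported there, with $\|(\Delta-n+2)f_v\|$ as small as we please. Let $E$ be the projection onto the $(n-2)$-eigenspace. Theorem~\ref{thm:BC} gives $\|Ef_v\|^2\ge\frac12$. Each point lies in at most $C_r$ of the supports, so $\sum_v|\langle f,f_v\rangle|^2\le C_r\|f\|^2$ for every $f$. Hence $C_r\operatorname{rank}E\ge\sum_v\|Ef_v\|^2\ge\frac12|V(\Fp)|$, and the rank tends to infinity.
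\end{proof}

\section{The planted eigenvalues}\label{sec:planted}

\subsection{Test eigenfunction}

\begin{lemma}\label{lem:survive}
Let $v_1,\dots,v_m$ be distinct walls of $M$, of which $l$ are exit walls. For $i\in[k]$ and any fixed signs, the probability that $\sigma_{v_1}^{\pm1}\cdots\sigma_{v_m}^{\pm1}$ fixes $i$ is $(1-ts_i)^l+O(2^m/p)$.
\end{lemma}

\begin{proof}
Condition on the sets $I_v$. If none equals $\{i\}$, then every factor fixes $i$. Otherwise let $v$ be the first such wall to act. The image of $i$ is $i\pm g_v+\sum_{w\in S}\pm g_w$ for some set $S$ of the other walls. For each of the at most $2^m$ choices of $S$, this equals $i$ with probability at most $1/|W_v|=1/p$.
\end{proof}

Fix $r$. Let $A(x)$ be the set of walls within distance $r$ of $x$. Let $\rho_x(\xi)$ be the ordered product of the $\sigma_v^{\pm1}$ over those $v\in A(x)$ that cross the ray from $x$ in direction $\xi$. Among the hyperplanes within distance $r$ of $x$, let $a$ be the $\nu$-measure of those crossing a given ray, and let $b(\xi,\xi')$ be the measure of those crossing both rays $\xi$ and $\xi'$. Writing $\delta_i\in\ell^2(\Omega)$ for the basis vector at $i$, we define
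\begin{equation}\label{eq:psi}
\psi_i(x)=\frac{e^{as_i}}{\sqrt{\bc(s_i)}}\int\rho_x(\xi)\delta_i\,d\xi .
\end{equation}

\begin{lemma}\label{lem:gram}
Uniformly for almost all $x,\xi,\xi'$,
\[
\E\langle\rho_x(\xi)\delta_i,\rho_x(\xi')\delta_i\rangle=K_i(\xi,\xi')+o(1),\qquad K_i(\xi,\xi'):=e^{-2s_i(a-b(\xi,\xi'))}.
\]
The kernel $K_i$ defines a positive rotation invariant operator of trace one. Moreover, $\E\|\psi_i(x)\|^2\le1+o(1)$.
\end{lemma}

\begin{proof}
By path independence for the family $A(x)$, the permutation $\rho_x(\xi)^{-1}\rho_x(\xi')$ is a product over the walls of $A(x)$ that cross exactly one of the two rays, each taken once. The number $l$ of exit walls among them satisfies $tl=2a-2b(\xi,\xi')+o(1)$. Lemma~\ref{lem:survive} gives the formula. The kernel $K_i$ is continuous, is a limit of positive kernels, and equals one on the diagonal, so its trace is one.

The hyperplanes separating $x$ from both $y$ and $y'$ have measure $\frac12(d(x,y)+d(x,y')-d(y,y'))$. Letting $y,y'$ go to infinity along the two rays gives $b(\xi,\xi')\le-\log\sin(\alpha/2)$, where $\alpha$ is the angle between them. Thus $e^{2as_i}\iint K_i\le\bc(s_i)$.
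\end{proof}

\subsection{Proof of Proposition \ref{prop:planted}}

Let $u\in\cH$ be the constant function with value $\delta_i-|\Omega|^{-1}\one$. Then
\[
\langle u,S_Ru\rangle=\int_{SM}\one[\rho(x,y)\text{ fixes }i]-|\Omega|^{-1}.
\]
By Lemmas~\ref{lem:equi} and~\ref{lem:survive}, this has mean $e^{-s_iR}+o(1)$. Resampling $v$ changes it by at most the measure $c_v$ of the $R$-neighborhood of $v$. We have $\sum_vc_v\le C_{j,R}$ and $c_v\le C_{j,R}\,p^{-n}$, so the variance is $o(1)$ by \eqref{eq:ES}. Hence $\langle u,S_Ru\rangle\to e^{-s_iR}$ in probability.

Suppose that the proposition fails for this $i$. Along a subsequence we can then choose labelings for which this convergence holds for every $R$, and for which $(\mu_i-\epsilon,\mu_i+\epsilon)$ contains no new eigenvalue. A vague limit $\mathfrak m$ of the spectral measures of $u$ gives this interval no mass. But $\int\varphi_R\,d\mathfrak m=e^{-s_iR}$, so $\mathfrak m$ has an atom at $\mu_i$ by Lemma~\ref{lem:atoms}. \qed

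\section{Locality of the spectral projection}\label{sec:local}

\subsection{Setup}

Let $T$ be the square of the operator that averages over balls of radius $1/2$, acting on $\cH$. It is an average of the spherical means of radius at most one, and $0\le T\le1$. We have $T=\widehat T(\Delta)$, where $\widehat T$ is strictly decreasing on $[0,n-2]$ and at most $\widehat T(n-2)$ afterwards. Put
\[
\theta=\widehat T(n-2),\qquad\tau=\widehat T(n-2-\epsilon/2),\qquad\tau_0=\widehat T(n-2-\epsilon),\qquad L=\lceil\log^2p\rceil,
\]
so that $0<\theta<\tau<\tau_0<1$. For $0\le m<L$, define
\[
f_m(u)=u^{-m}\min\{1,(u/\tau_0)^L\},\qquad P_m=f_m(T),\qquad P=P_0,
\]
with $f_m(0)=0$. Then $P_m=T^lP_{m+l}$ whenever $m+l<L$. The number of new eigenvalues in $[0,n-2-\epsilon]$ is at most $\|P\|_\HS^2$.

We identify a Hilbert--Schmidt operator $Y$ on $\cH$ with its kernel $x\mapsto Y(x)\in\ell^2_0(\Omega)\otimes\cH^*$. For random $Y$ we write
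\[
\tn{Y}^2=\E\|Y\|_\HS^2=\E\int_M\|Y(x)\|^2dx,\qquad\text{and we put}\qquad N=1+\tn P .
\]
Let $D_r(x)$ be the number of live walls within distance $r$ of $x$, and let $R_*=\sqrt{\log p}$.

\begin{dfn}
A random kernel $F$ is \emph{$(r,\kappa)$-local} if, for almost every $x$, the value $F(x)$ vanishes when $D_r(x)>\kappa$ and does not depend on the labels of the walls whose distance from $x$ lies in $(r,R_*]$.
\end{dfn}

Note that $F(x)$ may depend in any way on the walls beyond distance $R_*$. The goal of this section is the following.

\begin{prop}\label{prop:local}
For every $\delta>0$ there are $r$ and $\kappa$ such that, for all large $j$, some $(r,\kappa)$-local kernel $F$ satisfies $\tn F\le N$ and $\tn{P-F}\le\delta N$.
\end{prop}

\subsection{Initial bounds}

Let $T_M$ be the same averaging operator on $L^2(M)$. Pointwise, $\|T^lf\|\le T_M^l\|f\|$. On functions of mean zero, $T_M$ has norm at most $\theta$. So for every labeling and every $O\subseteq M$,
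\begin{equation}\label{eq:small}
\|\one_OT^l\|\le\theta^l+|O|^{1/2}.
\end{equation}
The kernel of $T$ is bounded with respect to Riemannian volume, so Lemma~\ref{lem:arith}(d) gives $\|T\|_\HS\le p^{C_j}$. The same bound then holds for $P$. We have
\begin{equation}\label{eq:fm}
f_m(u)\le\tau^{-m}f_0(u)\quad(u\ge\tau),\qquad f_m(u)\le\tau^{-m-1}(\tau/\tau_0)^Lu\quad(u\le\tau).
\end{equation}
Since $(\tau/\tau_0)^L$ is smaller than every power of $1/p$, every labeling satisfies
\begin{equation}\label{eq:Pm}
\|P_m\|_\HS\le\tau^{-m}(1+\|P\|_\HS).
\end{equation}

\begin{lemma}\label{lem:crowd}
There is $c>0$ such that for each $r$, all large $j$, all $\kappa\ge0$ and all $m\le L/2$,
\[
\tn{\one_{D_r\ge\kappa}P_m}\le C_re^{-c\kappa}\tau^{-m}N .
\]
\end{lemma}

\begin{proof}
We may assume $\kappa\le C_{j,r}$, since $D_r$ is bounded by such a constant. Within distance $r$ of a point there are $O_r(1)$ mixing walls and $O_r(1/t)$ exit walls. Each of the latter is live independently with probability $O(t)$. So $\E\int e^{D_r}\le C_r$. By Lemma~\ref{lem:arith}(b), the differences of $\int e^{D_r}$ satisfy $\sum_vc_v^2\le C_{j,r}\,p^{-n}$. McDiarmid's inequality shows that, outside an event of probability $e^{-p}$, we have $|\{D_r\ge\kappa\}|\le C_re^{-\kappa}$.

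Let $l$ be the largest integer with $\theta^l\ge e^{-\kappa/2}$. Write $P_m=T^lP_{m+l}$ and apply \eqref{eq:small} and \eqref{eq:Pm}. Outside the exceptional event, this gives
\[
\|\one_{D_r\ge\kappa}P_m\|_\HS\le C_r(\theta/\tau)^l\,\tau^{-m}(1+\|P\|_\HS).
\]
The exceptional event contributes at most $e^{-p/2}p^{C_j}\tau^{-m}$, which is negligible.
\end{proof}

\subsection{Resampling a wall}

\begin{lemma}\label{lem:infl}
For $m+1\le L/2$,
\[
\sum_v\tn{(T-T^v)P_m}^2\le C\tau^{-2m}N^2,\qquad \sum_v\tn{P_m-P_m^v}^2\le CL^2\tau^{-2m}N^2 .
\]
\end{lemma}

\begin{proof}
The operator $T-T^v$ has norm at most one, and its kernel vanishes unless both points are within distance one of $v$. It is zero unless $v$ is live before or after resampling. The resampled label is independent of $P_m$. So the first sum is at most
\[
\E\int(D_1(x)+C)\|P_m(x)\|^2dx\le C\sum_{\kappa\ge0}\tn{\one_{D_1\ge\kappa}P_m}^2,
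\]
and Lemma~\ref{lem:crowd} applies.

For the second sum, note that $\log f_m$ is an $L$-Lipschitz function of $\log u$. Hence, for $0\le u<u'$,
\[
|f_m(u)-f_m(u')|\le\big(1-(u/u')^L\big)\max\{f_m(u),f_m(u')\}\le L(u'-u)\max\{f_{m+1}(u),f_{m+1}(u')\}.
\]
Take matrix entries between an eigenbasis of $T$ and an eigenbasis of $T^v$, square, and sum. This gives
\[
\|P_m-P_m^v\|_\HS^2\le L^2\big(\|(T-T^v)P_{m+1}\|_\HS^2+\|(T-T^v)P^v_{m+1}\|_\HS^2\big).
\]
The two terms on the right have the same law, so the second bound follows from the first.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $O_v$ be the set of points whose distance from $v$ lies in $(r,R_*]$. By Lemma~\ref{lem:arith}(b), $|O_v|\le1/p$. Let $m$ be the largest integer with $\theta^m\ge p^{-1/2}$, so that $m\asymp\log p$. By \eqref{eq:small}, $\|\one_{O_v}(T^v)^l\|\le2\theta^l$ for $l\le m$. From $P=T^mP_m$ we get
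\[
P-P^v=\sum_{l=0}^{m-1}(T^v)^l(T-T^v)P_{l+1}+(T^v)^m(P_m-P_m^v).
\]
The $l$th summand is supported within distance $l+1$ of $v$, so it vanishes on $O_v$ if $l<r$. Lemma~\ref{lem:infl} now gives
\[
\Big(\sum_v\tn{\one_{O_v}(P-P^v)}^2\Big)^{1/2}\le CN\sum_{l\ge r}(\theta/\tau)^l+CNL(\theta/\tau)^m\le\big(C(\theta/\tau)^r+o(1)\big)N .
\]
Let $F_0(x)$ be the expectation of $P(x)$ over the labels of the walls $v$ with $x\in O_v$. By \eqref{eq:ES}, applied at each $x$, the last display also bounds $\tn{P-F_0}$. Choose $r$ so that it is at most $\delta N/2$ for large $j$. Then use Lemma~\ref{lem:crowd} to choose $\kappa$ with $\tn{\one_{D_r>\kappa}P}\le\delta N/2$. The kernel $F=\one_{D_r\le\kappa}F_0$ has the required properties.
\end{proof}

\section{Counting the small eigenvalues}\label{sec:count}

Fix $r$ and $\kappa$; in this section constants may depend on them. Write $\E_x=\E_{A(x)}$. For a random kernel $Y$, define the random vector
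\[
\ell_i(Y)=\int_M\E_x\langle\psi_i(x),Y(x)\rangle\,dx\in\cH^*,
\]
where the pairing is in $\ell^2(\Omega)$. Since $\psi_i(x)$ depends only on the labels in $A(x)$, Lemma~\ref{lem:gram} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:ell}
\E\|\ell_i(Y)\|^2\le(1+o(1))\tn Y^2 .
\end{equation}

\subsection{Correlations of a local kernel}

\begin{prop}\label{prop:two}
Uniformly over $(r,\kappa)$-local kernels $F$ with $\tn F\le1$,
\[
\E\langle F,S_RF\rangle=\sum_{i=1}^k\bc(s_i)e^{-s_iR}\,\E\|\ell_i(F)\|^2+O(e^{-R})+o(1).
\]
\end{prop}

\begin{proof}
We may assume that $R$ is large in terms of $r$, and that $j$ is large in terms of $R$. Put $(y,\eta)=\iota_R(x,\xi)$. By Lemma~\ref{lem:arith}(a), the walls near the segment from $x$ to $y$ are distinct in $M$, so their labels are independent. A \emph{middle wall} is one that crosses the segment and is not in $A(x)\cup A(y)$. Let $\rho_{\rm mid}$ be the ordered product over the middle walls, and put
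\[
\bar\rho=\E\rho_{\rm mid},\qquad U(x,\xi)=\E_x\big[\rho_x(\xi)^{-1}F(x)\big].
\]
Note that $\E\|U(x,\xi)\|^2\le\E\|F(x)\|^2$ for each $\xi$.

Call a wall \emph{long} if it is within distance $r+10$ of both $x$ and $y$. Call $(x,\xi)$ \emph{good} if no mixing wall is long. This property is invariant under $\iota_R$. By Lemma~\ref{lem:both}, at each $x$ the directions that are not good have measure $O(e^{-R})$. By Cauchy--Schwarz, we may discard or restore them in any integral below at a cost of $O(e^{-R})$. By Lemmas~\ref{lem:both} and~\ref{lem:equi}, for good $(x,\xi)$,
\begin{equation}\label{eq:long}
\PP(\text{some long wall is live})=O(e^{-R}).
\end{equation}

\emph{Step 1: separating the two ends.} We claim that
\begin{equation}\label{eq:sep}
\E\langle F,S_RF\rangle=\E\int_{\rm good}\langle U(x,\xi),\bar\rho\,U(y,\eta)\rangle+O(e^{-R}).
\end{equation}
Let $\cD$ be the event that no wall of $A(x)\cap A(y)$ is live. When $F(x)\ne0$, there are at most $\kappa$ live walls in $A(x)$. Lemma~\ref{lem:both} therefore gives
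\begin{equation}\label{eq:Dc}
\E\int_{SM}\one_{\cD^c}\|F(x)\|^2=O(e^{-R}),
\end{equation}
and the same holds with $y$ in place of $x$. So $\cD^c$ contributes $O(e^{-R})$ to the left side of \eqref{eq:sep}.

Suppose that the segment crosses $w\notin A(x)$ before $v\in A(x)$. Then $w$ separates the ball of radius $r$ about $x$ from the crossing point of $v$. So $v$ meets $w$, and $\sigma_v$ commutes with $\sigma_w$. Also, a wall of $A(x)$ that crosses the ray $\xi$ beyond $y$ belongs to $A(y)$. The same remarks apply at $y$. Hence on $\cD$,
\[
\rho(x,y)=\rho_x(\xi)\,\rho_{\rm mid}\,\rho_y(\eta)^{-1}.
\]
Condition on $\cD$ and on the labels of all walls other than the middle walls and those in $A(x)\cup A(y)$. Since $R+r\le R_*$ and $F$ is local, the three quantities $\rho_x(\xi)^{-1}F(x)$, $\rho_{\rm mid}$ and $\rho_y(\eta)^{-1}F(y)$ are then independent. With $U'(x,\xi)=\E_x[\one_{\cD^c}\rho_x(\xi)^{-1}F(x)]$, we obtain for good $(x,\xi)$
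\[
\E\big[\one_\cD\langle F(x),\rho(x,y)F(y)\rangle\big]=\PP(\cD)^{-1}\,\E\big\langle(U-U')(x,\xi),\bar\rho\,(U-U')(y,\eta)\big\rangle .
\]
Here $\PP(\cD^c)=O(e^{-R})$ by \eqref{eq:long}, and $\|U'\|^2\le\PP(\cD^c)\,\E_x[\one_{\cD^c}\|F(x)\|^2]$. With \eqref{eq:Dc}, this gives $\E\int_{\rm good}\|U'\|^2=O(e^{-2R})$, and \eqref{eq:sep} follows.

\emph{Step 2: the middle walls.} Fix a good $(x,\xi)$. Choose a mixing wall $v'$ that crosses the segment at a distance in $[r+1,r+2]$ from $x$, at an angle of at least $\pi/3$. Choose $v''$ in the same way near $y$. Both are middle walls, since $\sin(\pi/3)\sinh(r+1)>\sinh r$.

Any wall $w$ meeting both $v'$ and $v''$ is long. Indeed, the orthogonal projection of $v'$ to the line through $x$ and $y$ stays within distance one of its crossing point, and likewise for $v''$. So $w$ contains a geodesic whose projection covers the times $[r+3,R-r-3]$ of the segment. Such a geodesic passes within distance one of the points at times $r+5$ and $R-r-5$.

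Condition on the sets $I_v$, and suppose that no long wall is live. Let $\Pi_v$ be the projection on $\ell^2(\Omega)$ that averages over translations by $W_v$. For a mixing wall, let $Z_v$ be multiplication by $\one[\omega(v)\in[k]]$. For a live exit wall, let $Z_v$ be multiplication by $\one[\omega(v)\in I_v]$. The conditional mean of $\sigma_v^{\pm1}$ is
\[
Z_v+\Pi_v-Z_v\Pi_v\quad\text{(mixing wall)},\qquad 1-Z_v+Z_v\Pi_v\quad\text{(live exit wall)}.
\]
If $v$ and $w$ meet, then $Z_v$ commutes with $\Pi_w$. If they do not, then evaluation at $v$ maps $W_w$ onto $\Fp$ by Lemma~\ref{lem:arith}(a), and so $\|Z_v\Pi_w\|\le\sqrt{k/p}$.

Expand the product of these means into $O_{j,R}(1)$ monomials. We claim that a monomial containing both a $Z$ and a $\Pi$ contains factors $Z_v$ and $\Pi_w$ such that $v$ and $w$ do not meet. Suppose not. Each of $v'$ and $v''$ contributes at least one factor. They do not meet each other, since otherwise $v'$ would be long. So their factors are all of the same kind. A factor of the other kind then comes from a live wall that meets both, which is impossible.

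Choose such a pair $Z_v,\Pi_w$ as close together in the monomial as possible. Then $Z_v$ commutes with every factor between them, so the monomial has norm at most $\sqrt{k/p}$. The monomials without a $\Pi$ add up to $Z$, and the only monomial without a $Z$ is $\Pi$, where
\[
Z=\prod_{v\text{ mixing}}Z_v\prod_{v\text{ live exit}}(1-Z_v),\qquad \Pi=\prod_{v\text{ mixing}}\Pi_v,
\]
and the products run over middle walls. Averaging over the sets $I_v$ and using \eqref{eq:long}, we obtain in operator norm
\begin{equation}\label{eq:mid}
\bar\rho=\E Z+\Pi+O(e^{-R})+o(1).
\end{equation}

\emph{Step 3: the unmarked sheets.} Let $\phi$ run over an orthonormal basis of $\ell^2(\Omega)$, and put $h_\phi(x)^2=\sup_\xi\E\|\langle\phi,U(x,\xi)\rangle\|^2$. The permutation $\rho_x(\xi)$ is determined by which live walls of $A(x)$ cross the ray. So for a labeling with $F(x)\neq0$, it takes at most $2^\kappa$ values $\pi$ as $\xi$ varies. Therefore
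\begin{equation}\label{eq:h}
\sum_\phi\int h_\phi^2\le\E\int\sum_\pi\sum_\phi\|\langle\phi,\pi^{-1}F(x)\rangle\|^2\le2^\kappa .
\end{equation}

The operator $\E Z$ is diagonal in the basis $(\delta_\omega)$, with entries in $[0,1]$. Its entry at $\omega$ vanishes unless $\omega(v')\in[k]$. For $\omega\notin[k]$, Lemma~\ref{lem:arith}(b,c) shows that this confines $x$ to a deterministic set $O_\omega$ of measure at most $C_j/p$. So these entries contribute to \eqref{eq:sep} at most
\[
\sum_{\omega\notin[k]}\langle\one_{O_\omega}h_{\delta_\omega},S_Rh_{\delta_\omega}\rangle_{L^2(M)}\le\big(\varphi_R(n-2)+\sqrt{C_j/p}\,\big)2^\kappa=O(e^{-R})+o(1).
\]
Here we used $\lambda_1(M)\ge n-2$ and \eqref{eq:h}.

The operator $\Pi$ is diagonal in the basis of characters, and its entry at $\chi$ vanishes unless $\chi|_{W_{v'}}=1$. The same argument bounds the contribution of the nontrivial characters. The trivial character contributes nothing, because $U$ takes values in $\ell^2_0(\Omega)\otimes\cH^*$.

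\emph{Step 4: the marked sheets.} The entry of $\E Z$ at $i\in[k]$ is $(1-ts_i)^l$, where $l$ is the number of middle exit walls. By Lemmas~\ref{lem:both} and~\ref{lem:equi}, $tl=R-2a+O(e^{-R})+o(1)$. With $U_i=\langle\delta_i,U\rangle$, the previous steps give
\begin{equation}\label{eq:marked}
\E\langle F,S_RF\rangle=\sum_{i=1}^ke^{-s_i(R-2a)}\,\E\int_{SM}\langle U_i,U_i\circ\iota_R\rangle+O(e^{-R})+o(1).
\end{equation}

Let $J_x$ send $f\in L^2(S^{n-1})$ to $\int f(\xi)\rho_x(\xi)\delta_i\,d\xi$, regarded as a square integrable function of the labels in $A(x)$. Then $U_i(x,\cdot)=J_x^*F(x)$. By Lemma~\ref{lem:gram}, $J_x^*J_x=K_i+o(1)$ in operator norm, and hence $(J_x^*J_x)^{1/2}=K_i^{1/2}+o(1)$. The polar decomposition of $J_x$ therefore gives $U_i=K_i^{1/2}u+o(1)$ in mean square, for a random function $u$ on $SM$ with $\E\|u\|^2\le1$. By Lemma~\ref{lem:mixing},
\[
\E\int\langle U_i,U_i\circ\iota_R\rangle=\E\Big\|\int U_i\Big\|^2+O(Re^{-R})+o(1).
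\]
Finally, $\int U_i=e^{-as_i}\sqrt{\bc(s_i)}\,\ell_i(F)$, and $Re^{-s_iR}=O(1)$. Substituting into \eqref{eq:marked} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}

It remains to use the fact that $P$ is a contraction.

\begin{lemma}\label{lem:one}
For each $i\in[k]$, we have $(\E\|\ell_i(P)\|^2)^{1/2}\le1+o(N)$.
\end{lemma}

\begin{proof}
Put $Y(x)=\langle\psi_i(x),P(x)\rangle$. Then $\int Y$ is the functional $f\mapsto\langle\psi_i,Pf\rangle$. Since $\|P\|\le1$, Lemma~\ref{lem:gram} gives $\E\|\int Y\|^2\le1+o(1)$. By \eqref{eq:hoeff},
\[
\int Y-\ell_i(P)=\sum_S\int_{\{x\,:\,S\cap A(x)\ne\emptyset\}}Y_S(x)\,dx ,
\]
and the summands are orthogonal. By Lemma~\ref{lem:arith}(b), the domain of integration has measure at most $|S|/p$. So the mean square of this difference is at most
\[
\frac1p\sum_S|S|\int\E\|Y_S\|^2\le\frac1p\sum_v\E\int\|Y-Y^v\|^2\le\frac{C_jL^2N^2}{p}=o(N^2).
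\]
The second inequality uses Lemma~\ref{lem:infl} with $m=0$, and the fact that $\psi_i(x)$ is bounded and depends on $O_j(1)$ labels.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Fix a small $\delta>0$ and take $F$ from Proposition~\ref{prop:local}. Let $E$ be the spectral projection of $\Delta$ on $\cH$ onto $[0,n-2-\epsilon/2]$.

Every subsequence has a further subsequence along which the expected spectral measure of $F/N$ converges vaguely and the numbers $\E\|\ell_i(F)\|^2/N^2$ converge, say to $m_i$. By Proposition~\ref{prop:two} and Lemma~\ref{lem:atoms}, the limit measure equals $\sum_im_i\delta_{\mu_i}$ on $[0,n-2)$. Since $[0,n-2-\epsilon/2]$ is compact, it follows that
\[
\tn{EF}^2\le\sum_{i=1}^k\E\|\ell_i(F)\|^2+o(N^2).
\]
By \eqref{eq:ell} and Lemma~\ref{lem:one}, $(\E\|\ell_i(F)\|^2)^{1/2}\le1+\delta N+o(N)$. By \eqref{eq:fm}, $\tn{(1-E)P}=o(1)$. Therefore
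\[
N-1=\tn P\le\tn{EF}+\delta N+o(1)\le\sqrt k\,(1+\delta N)+\delta N+o(N).
\]
For small $\delta$ this shows that $N$ is bounded. Letting $\delta\to0$ then gives $\limsup_j\tn P^2\le k$. Since $\|P\|_\HS^2$ is at least the number of new eigenvalues in $[0,n-2-\epsilon]$, the proposition follows.
\end{proof}

\appendix
\section{The endpoint $n-2$}\label{app}

This appendix justifies the remark after Corollary~\ref{cor:exact} and is not used elsewhere. The test function is the power of the gradient that Li and Wang \cite{LW} use for harmonic functions.

\begin{prop}
Let $n\ge4$. A closed connected Riemannian $n$-manifold with $\mathrm{Ric}\ge-(n-1)$ and with $\lambda_1$ sufficiently small in terms of $n$ satisfies $\lambda_2\le n-2+C_n\lambda_1^{1/24}$.
\end{prop}

\begin{proof}
We may assume $\lambda_2\ge1$. Put $\lambda=\lambda_1$ and $\gamma=\lambda^{1/4}$. Let $u$ be a real eigenfunction for $\lambda$, let $h=|\nabla u|$, and let $w$ be the component of $u^2$ orthogonal to $1$ and $u$. After multiplying $u$ by a constant, we have $w=(u-1)(u+\sigma)$ with $0<\sigma\le1$. Then $\int u^2=\sigma$, and we put $e=\int h^2=\lambda\sigma$.

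We have $\int u^4\le\sigma+\|w\|^2$ and $\|w\|^2\le\|\nabla u^2\|^2=\frac43\lambda\int u^4$. Hence $\int u^4\le2\sigma$, and both $\|w\|^2$ and $\|uh\|^2$ are $O(e)$. Integrating Bochner's formula against $h^2$ gives $\|h\nabla^2u\|^2\le n\int h^4$. Integration by parts gives $\int h^4\le\lambda\|uh\|^2+2\|uh\|\|h\nabla^2u\|$. So $\int h^4=O(e)$.

On a set of measure $O(e/\gamma^2)=O(\gamma^2\sigma)$, the integral of $u^2$ is $O(\gamma\sigma)$. A function $\phi$ supported on such a set is therefore almost orthogonal to $1$ and $u$, and
\begin{equation}\label{eq:poinc}
\|\nabla\phi\|^2\ge(1-C\gamma)\lambda_2\|\phi\|^2 .
\end{equation}

Let $\gamma\le t\le1/8$. Integrate $\Delta w=2\lambda u^2-2h^2-\lambda(1-\sigma)u$ against the truncation of $w$ at $\pm t$. This gives $\int_{|w|\le t}|\nabla w|^2\le2te+C\sqrt\lambda\,e=O(te)$. On this set, $|\nabla w|^2=((1+\sigma)^2+4w)h^2\ge h^2/2$. Applying \eqref{eq:poinc} to $\min\{1,(2|w|/t-1)_+\}$ gives $|\{|w|>t\}|=O(e/t)$. Together these show that
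\[
\int\min\{h,t\}^2=O(te).
\]
For a small constant $t_0$, it follows that $\int_{h>t_0}h^2\ge e/2$. Since $\int h^4=O(e)$, we get $|\{h>t_0\}|\ge ce$. Put $\alpha=\frac{n-2}{n-1}$ and $f=(h^\alpha-\gamma^\alpha)_+$. Then $\|f\|^2\ge ce$, and $|\{f>0\}|=O(e/\gamma)$.

Considering the traceless part of the Hessian gives $|\nabla^2u|^2\ge\frac n{n-1}|\nabla h|^2-\lambda|u||\nabla h|$. Bochner's formula then shows that, where $h>0$,
\[
\Delta h^\alpha\le(n-2+\lambda)h^\alpha+\lambda|u|h^{-1}|\nabla h^\alpha| .
\]
Integrate against $f$, and use $f/h\le1/\gamma$ and $\lambda\|u\|/\gamma=\gamma\sqrt e$. This gives
\[
\|\nabla f\|^2\le(n-2+\lambda)\big(\|f\|^2+C\gamma^{\alpha-1/2}\sqrt e\,\|f\|\big)+\gamma\sqrt e\,\|\nabla f\| .
\]
Since $\alpha-\frac12\ge\frac16$ and $\sqrt e\le C\|f\|$, we get $\|\nabla f\|^2\le(n-2+C\gamma^{1/6})\|f\|^2$. Now apply \eqref{eq:poinc} to $f$.
\end{proof}

\end{document}
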